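\documentclass[12pt]{amsart}

\title{A prime number theorem for smooth time changes of linear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref, enumitem}
\usepackage[centering]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\meas}{meas}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newenvironment{boldproof}[1][\proofname]{\proof[\bf #1:]}{\endproof}

\begin{document}

\begin{abstract}
We show that every orbit of a smooth time change of a minimal linear flow on $\T^D$ is equidistributed at prime times, provided that the time-one map is totally ergodic. There is no restriction on the dimension or on the frequency, so the result applies to Fayad's analytic mixing flows and answers a question of Kanigowski.
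\end{abstract}

\maketitle


\section{Introduction}

Let $T$ be a homeomorphism of a compact metric space $X$, and let $\Lambda$ be the von Mangoldt function. The system $(X,T)$ satisfies a \textit{prime number theorem} if
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\Lambda(n)f(T^nx)
\]
exists for every continuous $f$ and every $x\in X$. The same averages with the M\"obius function in place of $\Lambda$ are the subject of Sarnak's conjecture \cite{Sarnak}. The main tools for that conjecture \cite{Katai,BSZ,MR}, like the recent work on two-point correlations \cite{OpenAI}, exploit the small prime factors of a typical integer, and they give no information at the primes.

Prime number theorems are known for rotations, by Vinogradov's theorem, for nilsystems \cite{GT1}, and for several symbolic systems \cite{MauduitRivat,Mullner}. The first natural smooth class that is not algebraic was treated by Kanigowski, Lema\'nczyk, and Radziwi{\l}{\l} \cite{KLR}, who proved the theorem for uniquely ergodic analytic skew products on $\T^2$.

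This paper concerns \textit{time changes of linear flows}. Given $\alpha\in\R^D$ and a positive function $\rho\in C^\infty(\T^D)$, let $(T_t)_{t\in\R}$ be the flow of the vector field $\alpha/\rho$ on $\T^D$. If the coordinates of $\alpha$ are linearly independent over $\Q$, then its only invariant probability measure is the measure $\nu$ proportional to $\rho(y)\,dy$. For Diophantine $\alpha$ the flow is conjugate to a linear one \cite{Kolmogorov}. For Liouville $\alpha$ it can be weakly mixing \cite{Shklover}, and Fayad \cite{Fayad} showed that on $\T^3$ it can be mixing, even with $\rho$ analytic.

In dimension two these flows are rigid. De Faveri \cite[Corollary 1]{deFaveri} used a polynomial rate of rigidity to prove that all their maps are M\"obius disjoint, assuming only $C^{1+\eps}$ smoothness. At the primes, Kanigowski \cite{Kanigowski} proved a prime number theorem for a family of weakly mixing time changes on $\T^2$ with specially constructed frequencies, and Benda \cite{Benda} obtained dense prime orbits for a larger family. Kanigowski also asked for a mixing system that satisfies a prime number theorem.

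Our main result covers all smooth time changes, in every dimension:

\begin{theorem}\label{main_thm}
Let $\alpha\in\R^D$ have rationally independent coordinates, and let $\rho\in C^\infty(\T^D)$ be positive. If $T_t$ is totally ergodic for $\nu$, then for every continuous $f$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\Lambda(n)f(T_{nt}y)=\int f\,d\nu
\]
uniformly in $y\in\T^D$. This applies to all but countably many $t$, and to every $t\ne0$ if the flow is weakly mixing.
\end{theorem}

It follows from a quantitative statement with no ergodic hypothesis. Let $c_l$ be the Ramanujan sum, and let $\Lambda_Z:=\sum_{l\le Z}\frac{\mu(l)}{\varphi(l)}c_l$ be Heath-Brown's periodic model for $\Lambda$ \cite{HB}.

\begin{theorem}\label{quant_thm}
There is $c=c(D)>0$ such that for any $\alpha\in\R^D$, positive $\rho\in C^\infty(\T^D)$, $f\in C^\infty(\T^D)$, and $B\ge1$,
\[
\frac1N\sum_{n\le N}\big(\Lambda(n)-\Lambda_Z(n)\big)f(T_ny)\ll_{\alpha,\rho,f,B}Z^{-c}
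\]
uniformly in $y\in\T^D$ and $1\le Z\le(\log N)^B$.
\end{theorem}

The proof uses Vaughan's identity, so it requires control of $\sum a_mb_nf(T_{mn}y)$ with both variables as large as $N^{1/2}$. As is pointed out in \cite{KLR}, a direct analysis of such sums for smooth systems reaches at best the case where one variable is a tiny power of $N$. Our main new observation is that for time changes the short sums control all the others (Lemma \ref{short_lemma}). Every dilate of an orbit is nearly constant on long arithmetic progressions, and this allows us to extract a small prime factor from both $m$ and $n$, with a power-saving error. The extraction is that of the Tur\'an--Kubilius inequality, as used in \cite{Katai,BSZ}, but we apply it to the matrix $(f(T_{mn}y))$ and not to the arithmetic coefficients.

The short sums see the orbit at nearly consecutive times, where it is a combination of few linear phases. We analyze them in Section \ref{inverse_section} by adapting the work on Fourier uniformity of Matom\"aki, Radziwi{\l}{\l}, and Tao \cite{MRT} and of Walsh \cite{Walsh1,Walsh2}. They are small apart from the contribution of some functions $e(ax/q)x^{it}$, in which $q$ can be a power of $N$. In Section \ref{major_section} we remove the large moduli using the polynomial complexity of the flow. Section \ref{applications_section} contains applications to mixing systems, special flows, and products.

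We make no attempt to lower the smoothness to that of \cite{deFaveri}. The constant in Theorem \ref{quant_thm} is ineffective, because of Siegel's theorem.

\subsection*{Notations}
We write $e(x):=e^{2\pi ix}$, $\|\cdot\|$ for the distance to $\Z$ (or for the operator norm of a matrix), and $x\sim Y$ for $Y<x\le2Y$. The set of primes $p\sim Y$ is $\cP_Y$, and $\E$ denotes an average or the mean of a periodic function. A \textit{progression} is a finite arithmetic progression. The parameter $N$ tends to infinity along some sequence and is assumed large. Any object may depend on $N$, except for constants and exponents. A function on $(N,2N]$ is defined at the integers and extended by zero, and
\[
\langle v,w\rangle:=\sum_{x\sim N}\frac{v(x)\overline{w(x)}}{x}.
\]


\section{Reduction of Theorem \ref{main_thm} to a criterion for sequences}

A function $w$ on $(Y,2Y]$ is \textit{$H$-linear} if $(Y,2Y]$ is divided into $O(Y/H)$ intervals of length at most $H$, called \textit{pieces}, and on each piece $w(x)=b\,e(\theta x)$ for some $|b|\le1$ and $\theta\in\T$. Consider the following conditions on a function $u$ on $(N,2N]$ with $|u|\le1$.

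\begin{enumerate}[label={(H\arabic*)}]
\item\label{H1} There is $s$ such that, for each $2\le J\le N^{1/2}$, all the blocks $(u(x+j))_{1\le j\le J}$ with $N\le x\le2N-J$ lie within $O(1/J)$, in the supremum norm, of a set of $O(J^s)$ vectors.
\item\label{H2} For every $\eta>0$ there is $c>0$ such that any progression of $J\ge N^\eta$ integers can be partitioned into at most $JN^{-c}$ progressions, on each of which $u$ varies by at most $N^{-c}$.
\item\label{H3} For some $\eta>0$, the function $u$ is within $O(N^{-\eta})$ of a sum of $N^{o(1)}$ functions that are $N^\eta$-linear.
\end{enumerate}

The proof of our theorems splits into an arithmetic statement and a dynamical one.

\begin{proposition}\label{criterion_prop}
If $u$ satisfies \ref{H1}--\ref{H3} and $B$ is fixed, then $\langle\Lambda-\Lambda_Z,u\rangle\ll Z^{-c}$ uniformly for $1\le Z\le(\log N)^B$, where $c>0$ depends only on $s$.
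\end{proposition}

\begin{lemma}\label{dynamics_lemma}
Fix $\alpha\in\R^D$, a positive $\rho\in C^\infty(\T^D)$, and $f\in C^\infty(\T^D)$ with $|f|\le1$. For any points $y=y_N$, the function $u(x):=\frac{x}{2N}f(T_xy)$ satisfies \ref{H1}--\ref{H3} along a subsequence, with $s=2D+1$.
\end{lemma}

\begin{boldproof}[Proof of Theorem \ref{quant_thm}]
We may take $f$ real with $|f|\le1$. The terms $n\le N^{1/2}$ are negligible, so by a dyadic decomposition it suffices to bound $Z^c|\langle\Lambda-\Lambda_Z,u\rangle|$ uniformly in $N$, $y$, and $Z\le(\log N)^{2B}$, with $u$ as in Lemma \ref{dynamics_lemma}. If this quantity tended to infinity along some sequence, then Lemma \ref{dynamics_lemma} and Proposition \ref{criterion_prop} would give a subsequence along which it is bounded.
\end{boldproof}

\begin{boldproof}[Proof of Theorem \ref{main_thm}]
Replacing $\alpha$ by $t\alpha$, we may assume $t=1$. If $\nu'$ is a $T_q$-invariant probability measure, then $\frac1q\int_0^q(T_r)_*\nu'\,dr$ is invariant under the flow, hence equal to $\nu$. Since $\nu$ is ergodic for $T_q$, this forces $\nu'=\nu$. So every $T_q$ with $q\geq 1$ is uniquely ergodic, and for fixed $Z$ we get
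\[
\frac1N\sum_{n\le N}\Lambda_Z(n)f(T_ny)\to\E(\Lambda_Z)\int f\,d\nu=\int f\,d\nu
\]
uniformly in $y$. Letting $Z\to\infty$ in Theorem \ref{quant_thm} gives the result for smooth $f$, and uniform approximation gives it for continuous $f$. Finally, for $t\neq0$ the map $T_t$ is totally ergodic unless the flow has a non-zero eigenvalue in $t^{-1}\Q$, and there are only countably many eigenvalues.
\end{boldproof}


\section{Progressions and some arithmetic estimates}

We use the following standard facts.

\begin{enumerate}[label={(E\arabic*)}]
\item\label{E1} For every $\eta>0$ there is $c>0$ such that, if $N^\eta\le Y\le N$, $I\subset(Y,2Y]$ is an interval, $|t|\le N^4$, and $g$ has period $q$ with $|g|\le1$, then
\[
\sum_{x\in I}g(x)x^{it-1}=\E(g)\int_Ix^{it-1}dx+O(qN^{-c}).
\]
This is Euler summation for $|t|\le Y^{1/2}$, and van der Corput's method for larger $t$ \cite[Chapter 8]{IK}.
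\item\label{E2} There is a function $h$ with $\int|h|\ll\log N$ such that $1_{n\sim N}=\int_\R n^{i\xi}h(\xi)\,d\xi$ for all integers $n\ge1$. It is the Fourier transform of a trapezoid.
\item\label{E3} If $P\ge N^\eta$, $|a_p|\le1$, and $0<\delta<1/2$, then the set of $|t|\le N^3$ with $|\sum_{p\in\cP_P}a_pp^{it}|\ge\delta P$ is covered by $\delta^{-O_\eta(1)}$ unit intervals. This follows from the mean value theorem \cite[Theorem 9.1]{IK} applied to the $k$-th power of the sum, with $P^k\ge N^3$, since the derivative of the sum is $O(P)$.
\item\label{E4} Let $0<\delta<1/2$, $\epsilon\le\delta/4$, and $L\ge\delta^{-2}$. If $\|n\gamma-\theta\|\le\epsilon$ for at least $\delta L$ integers $n$ in an interval of length $L$, then $\|r\gamma\|\le\delta^{-O(1)}\epsilon/L$ for some $1\le r\le\delta^{-O(1)}$. See \cite[Lemma 3.2]{GT2}.
\item\label{E5} For fixed $A$ and $B$, primitive $\chi$ of conductor at most $(\log N)^B$, and $|t|\le N^3$,
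\[
\langle\Lambda,\chi x^{it}\rangle=1_{\chi=1}\int_N^{2N}x^{-it-1}dx+O\big((\log N)^{-A}\big).
\]
This follows from Siegel's theorem and the Vinogradov--Korobov zero-free region \cite[Chapter 9]{Montgomery}.
\end{enumerate}

The next lemma is as in Gowers \cite[Section 5]{Gowers}.

\begin{lemma}\label{partition_lemma}
For each $k$ there is $c>0$ with the following property. Given a real polynomial $F$ of degree at most $k$, any progression of large length $J$ can be partitioned into at most $J^{1-c}$ progressions, on each of which $F$ is congruent modulo $1$ to a real polynomial of degree at most $k$ that varies by at most $J^{-c}$.
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{partition_lemma}]
We may assume that the progression is $[1,J]$. Let $\theta$ be the coefficient of degree $k$. By Weyl's inequality there is $d\le J^{1/2}$ with $\|d^k\theta\|\ll J^{-c'}$, for some $0<c'=c'(k)\leq 1/2$. Split $[1,J]$ into progressions of step $d$ and length $\asymp J^{c'/2k}$. On each of them, $F$ is congruent to a polynomial of degree less than $k$ plus a monomial of size $O(J^{-c'/2})$. Now induct on $k$.
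\end{boldproof}

Partitions of this kind can be iterated. Indeed, if $J$ points are split into $JN^{-c}$ progressions, then those shorter than $N^{c/2}$ cover at most $JN^{-c/2}$ points. We break these into singletons and subdivide the others. We do this below without comment.

In particular, \ref{H2} is preserved under products. It also holds for $e(ax/q)x^{it}$ on $(N,2N]$ when $|t|\le N^3$, with $c$ depending only on $\eta$. To see this, cut the progression into blocks of diameter $N^{1-\eta/4}$, on which $t\log x$ is a polynomial of bounded degree up to $O(1/N)$, and apply Lemma \ref{partition_lemma}.

Define
\[
\omega_P(m):=\frac1{|\cP_P|}\sum_{p\in\cP_P}p\,1_{p\mid m}=1+\E_{p\in\cP_P}c_p(m).
\]
If $P$ is a fixed power of $N$, then an integer $m\le2N$ has $O(1)$ divisors in $\cP_P$, so $\omega_P(m)\ll\log N$.

\begin{lemma}\label{multiples_lemma}
Let $Y\le N$, and let $|F|\le1$ on $[1,Y]$. Suppose that $[1,Y]$ is partitioned into at most $YN^{-c}$ progressions, on each of which $F$ varies by $O(N^{-c})$. If $P\le N^{c/4}$ is a fixed power of $N$, then
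\[
\sum_{m\le Y}(\omega_P(m)-1)F(m)\ll YP^{-1/2}.
\]
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{multiples_lemma}]
Up to an error $O(YN^{-c})$, we may assume that $F$ is constant on each progression. Singletons are given step $1$. Fix $p\in\cP_P$, and let $Z_p$ be the union of the progressions whose step is divisible by $p$. The sum of $p1_{p\mid m}-1$ is $O(P)$ over each of the other progressions, and also over $[1,Y]$. Subtracting, we get
\[
\sum_{m\in Z_p}p1_{p\mid m}=|Z_p|+O(PYN^{-c}).
\]
Therefore $\sum_m(p1_{p\mid m}-1)F(m)\ll|Z_p|+PYN^{-c}$. Each step has $O(1)$ divisors in $\cP_P$, so $\sum_p|Z_p|\ll Y$, and we finish by averaging over $p$.
\end{boldproof}

\begin{lemma}\label{character_lemma}
Let $\chi$ be primitive modulo $q$, and let $\chi_1,\dots,\chi_{2k}\in\{\chi,\bar\chi\}$. If $j_1,\dots,j_{2k}\in[1,J]$ and $j_1$ differs from all the other $j_i$, then
\[
\E_x\prod_i\chi_i(x+j_i)\ll_kJ^{2k}q^{-1/7k}.
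\]
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{character_lemma}]
Put $\Delta:=\prod_{i\ge2}(j_i-j_1)$. By the Chinese remainder theorem, it suffices to prove the bound $2k\,q^{-1/6k}p^v$ when $q=p^a$ and $p^v\,\|\,\Delta$. For $a=1$ this is trivial if $v\geq 1$, and follows from Weil's bound \cite[Theorem 11.23]{IK} if $v=0$.

For $a\ge2$, let $b:=\lfloor a/2\rfloor\ge a/3$ and write $x=y+p^{a-b}z$. The map $z\mapsto\chi(1+p^{a-b}z)$ is a primitive additive character modulo $p^b$. Hence the sum over $z$ vanishes unless $p^b$ divides
\[
G(y):=\sum_i\pm\prod_{i'\ne i}(y+j_{i'}),
\]
where the signs record whether $\chi_i$ is $\chi$ or $\bar\chi$. Since $G(-j_1)=\pm\Delta$, the content of $G$ divides $\Delta$. Factoring $G$ over $\overline{\Q}_p$, we see that the roots of this congruence lie in at most $2k$ balls of radius $p^{-(b-v)/2k}$. This gives the bound.
\end{boldproof}


\section{Structure of time changes: the proof of Lemma \ref{dynamics_lemma}}

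We have $T_ty=y+\sigma(y,t)\alpha$, where $\sigma$ is defined by
\begin{equation}\label{sigma_eq}
\int_0^{\sigma(y,t)}\rho(y+r\alpha)\,dr=t.
\end{equation}
Call $(\alpha,\rho)$ \textit{admissible} if $|\alpha|\le N^{o(1)}$, $\rho$ is a trigonometric polynomial of degree $N^{o(1)}$, and $\rho\asymp1$. The next lemma is the classical conjugacy of \cite{Kolmogorov}, applied only to the non-resonant frequencies.

\begin{lemma}\label{average_lemma}
Let $(\alpha,\rho)$ be admissible, with $\alpha\ne0$. Let $V\subset\R^D$ be a rational subspace such that $|k\cdot\alpha|\ge N^{-o(1)}|\alpha|$ for all frequencies $k\notin V$ of $\rho$. Let $\bar\rho$ be the part of the Fourier series of $\rho$ supported on $V$, and define $\bar\sigma$ and $\bar T_t$ from $(\alpha,\bar\rho)$.

Then $\bar\rho\asymp1$, and there is $h:\T^D\to\R$, with $\|h\|_{C^r}\le N^{o(1)}$ for every fixed $r$, such that $\Phi(z):=z+h(z)\alpha/|\alpha|$ is surjective and
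\begin{equation}\label{conj_eq}
\sigma(\Phi(z),t)=\bar\sigma(z,t)+\frac{h(\bar T_tz)-h(z)}{|\alpha|}.
\end{equation}
In particular, $T_t\circ\Phi=\Phi\circ\bar T_t$.
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{average_lemma}]
By rescaling time we may assume $|\alpha|=1$. The function $\bar\rho$ is an average of translates of $\rho$, so $\bar\rho\asymp1$. Dividing Fourier coefficients gives $\rho-\bar\rho=\alpha\cdot\nabla\psi$, with $\|\psi\|_{C^r}\le N^{o(1)}$. Define $h$ by
\[
\int_0^{h(z)}\rho(z+r\alpha)\,dr=-\psi(z).
\]
Then $|h|\le N^{o(1)}$, and implicit differentiation bounds the derivatives, since it only requires division by $\rho$. The map $\Phi$ is homotopic to the identity, so it is surjective. Writing $\bar\sigma=\bar\sigma(z,t)$, we have
\begin{align*}
\int_{h(z)}^{\bar\sigma+h(\bar T_tz)}\rho(z+r\alpha)\,dr&=\psi(z)+\int_0^{\bar\sigma}\rho(z+r\alpha)\,dr-\psi(\bar T_tz)\\
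&=\int_0^{\bar\sigma}\bar\rho(z+r\alpha)\,dr=t,
\end{align*}
which is \eqref{conj_eq}.
\end{boldproof}

\begin{lemma}\label{polynomial_lemma}
Given $D$, $\eta>0$, and $A\ge1$, there are $c>0$ and $k$ such that the following holds for admissible $(\alpha,\rho)$ and $y\in\T^D$. Any progression of $J\ge N^\eta$ real numbers in $[-N^A,N^A]$ can be partitioned into at most $JN^{-c}$ progressions, on each of which $\sigma(y,\cdot)$ is within $N^{-A}$ of a polynomial of degree at most $k$.
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{polynomial_lemma}]
We induct on $D$, the case $D=0$ being trivial. Note that
\begin{equation}\label{second_derivative_eq}
\partial_t^2\sigma(y,t)=-\frac{\alpha\cdot\nabla\rho}{\rho^3}(T_ty).
\end{equation}
If $|\alpha|\le N^{-4A}$, this shows that $\sigma(y,\cdot)$ is within $N^{-A}$ of a linear function on the whole range. So assume $|\alpha|>N^{-4A}$.

Let $K=N^{o(1)}$ bound the frequencies of $\rho$. By Cramer's rule, $D$ independent integer vectors of length at most $K$ cannot all satisfy $|k'\cdot\alpha|\le c_DK^{1-D}|\alpha|$, if $c_D>0$ is small. So the frequencies with this property lie in a hyperplane $V$ spanned by integer vectors of length at most $K$, and Lemma \ref{average_lemma} applies. Let the rows of a matrix $L$ be a basis of $V\cap\Z^D$ with entries $K^{O(1)}$. Then $\bar\rho(z)=\rho'(Lz)$, where $(L\alpha,\rho')$ is admissible on $\T^{D-1}$, and $\bar\sigma(z,t)=\sigma'(Lz,t)$ for the corresponding $\sigma'$.

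Write $y=\Phi(z)$. By the inductive hypothesis with $6A$ in place of $A$, we can pass to progressions on which $\bar\sigma(z,t)=F(t)+O(N^{-6A})$, with $F$ a polynomial of bounded degree. Apply Lemma \ref{partition_lemma} to each coordinate of $F\alpha$. On the resulting progressions,
\[
\bar T_tz=z_0+R(t)+O(N^{-6A+o(1)}),
\]
where $R$ is a polynomial of bounded degree with $|R|\le N^{-c'}$, for some $c'>0$. Now replace $h$ in \eqref{conj_eq} by its Taylor polynomial at $z_0$, of order $r>6A/c'$. The total error is $|\alpha|^{-1}N^{-6A+o(1)}\le N^{-A}$, and the main term is a polynomial in $t$ of bounded degree.
\end{boldproof}

\begin{boldproof}[Proof of Lemma \ref{dynamics_lemma}]
Differentiating \eqref{sigma_eq} shows that $T_j$ is $O(j)$-Lipschitz for $j\geq 1$. A $J^{-2}$-net of $\T^D$, together with a $J^{-1}$-net for the value of $x/2N$, gives \ref{H1}.

Since $\rho$ is smooth, it is within $N^{-3}$ of a truncation of its Fourier series of degree $N^{o(1)}$. Replacing $\rho$ by this truncation moves $T_xy$ by $O(N^{-2})$ for $x\le2N$, so we may assume that $(\alpha,\rho)$ is admissible. Then \ref{H2} follows from Lemma \ref{polynomial_lemma}, and Lemma \ref{partition_lemma} applied to the coordinates of $\sigma\alpha$.

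For \ref{H3} we may assume $\alpha\ne0$. Let $m\ge0$ be the largest integer such that, along some subsequence and for some $0<\eta<1$, there are linearly independent $k_1,\dots,k_m\in\Z^D$ with
\[
|k_i|\le N^{o(1)}\qquad\text{and}\qquad|k_i\cdot\alpha|\le N^{-\eta}.
\]
Pass to this subsequence, and let $V$ be the span of the $k_i$. By maximality, the frequencies $k\notin V$ of $\rho$ satisfy $|k\cdot\alpha|\ge N^{-o(1)}$. By Cramer's rule, those in $V$ satisfy $|k\cdot\alpha|\le N^{-\eta+o(1)}$.

Lemma \ref{average_lemma} gives $f(T_xy)=(f\circ\Phi)(\bar T_xz)$. All derivatives of $f\circ\Phi$ of fixed order are $N^{o(1)}$, so $f\circ\Phi$ is within $N^{-1}$ of a truncation of its Fourier series of degree $N^{o(1)}$. Each term of that truncation is a multiple of $e((k\cdot\alpha)\bar\sigma(z,x))$, with a coefficient of modulus at most $1$. By \eqref{second_derivative_eq} we have $|\partial_t^2\bar\sigma|\le N^{-\eta+o(1)}$. So on intervals of length $N^{\eta/4}$ the phase is linear and $x/2N$ is constant, up to $N^{-\eta/2+o(1)}$. This gives \ref{H3} with $\eta/4$.
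\end{boldproof}


\section{From long to short bilinear sums}\label{short_section}

Fix $0<\upsilon<1/10$ and let $U:=N^\upsilon$. For $v$ on $(N,2N]$, define
\[
\|v\|_{\II}:=\sup\frac1N\Big|\sum_{m\sim M,\ n\sim M'}a_mb_nv(mn)\Big|,
\]
the supremum being over $M,M'\ge U$ and $|a_m|,|b_n|\le1$. Let $\cT:=\frac{2\pi}{\log2}\Z$, so that $\int_Y^{2Y}x^{it-1}dx=0$ for non-zero $t\in\cT$. A function on $(N,2N]$ is \textit{$Q$-major} if it is a linear combination of at most $Q$ functions
\[
e(ax/q)x^{it}\qquad\text{with}\qquad q\le Q,\quad t\in\cT,\quad|t|\le N^3,
\]
and its coefficients have modulus at most $Q$.

\begin{proposition}\label{structure_prop}
Suppose that $u$ satisfies \ref{H2} and \ref{H3}. For any $\kappa>0$ there are $c>0$ and an $N^\kappa$-major function $u^\sharp$ such that $\|u-u^\sharp\|_{\II}\ll N^{-c}$.
\end{proposition}

Condition \ref{H3} remains true if $\eta$ is decreased, so we may take $\eta\le1/4$ as small as we please. Put $P:=N^{\eta/100}$ and $\cP:=\cP_P$. For an integer $x\geq 1$ let $M_x(v)$ be the matrix $(v(pqx))_{p,q\in\cP}$, and define the seminorm
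\[
\|v\|_*^2:=\frac1N\sum_x\|M_x(v)\|^2.
\]
Only $x\asymp N/P^2$ contribute. Comparing the operator norm with the Hilbert--Schmidt and the Schatten $4$-norms, we get
\begin{equation}\label{star_eq}
\|v\|_*^2\ll\frac1N\sum_x|v(x)|^2,\qquad
\|v\|_*^4\ll\frac1{NP^2}\sum_x\sum_{q,q'\in\cP}\Big|\sum_{p\in\cP}v(pqx)\overline{v(pq'x)}\Big|^2.
\end{equation}

\begin{lemma}\label{short_lemma}
Let $v=\sum_i\lambda_iv_i$, where $\sum|\lambda_i|\le R$, $|v_i|\le1$, and all the $v_i$ satisfy \ref{H2} with the same constants. If $\eta$ is small in terms of $\upsilon$ and these constants, then
\[
\|v\|_{\II}\ll N^{o(1)}\big(\|v\|_*+RP^{-1/4}\big).
\]
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{short_lemma}]
Let $M,M'\ge U$ with $MM'\le2N$, and let $K$ be the matrix $(v(mn))$ with $m\le2M$ and $n\le2M'$. It suffices to show that $\|K\|\ll N^{1/2+o(1)}(\|v\|_*+RP^{-1/4})$. Let $\Omega$ denote a diagonal matrix with entries $\omega_P(m)$, of the appropriate size.

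Two applications of \ref{H2} show that, for any $n$ and $n'$, the function $m\mapsto v_i(mn)\overline{v_{i'}(mn')}$ satisfies the hypothesis of Lemma \ref{multiples_lemma} on $[1,2M]$. The constant $c$ depends only on $\upsilon$ and the constants in \ref{H2}, so $P\le N^{c/4}$ for small $\eta$. Hence the entries of $K^*(\Omega-I)K$ are $O(R^2MP^{-1/2})$, and its norm is $O(R^2NP^{-1/2})$. By symmetry the same bound holds for $K(\Omega-I)K^*$. Since $\|\Omega\|\ll\log N$,
\begin{align*}
\|K\|^2&\le\|\Omega^{1/2}K\|^2+O(R^2NP^{-1/2})\\
&\le\|\Omega^{1/2}K\Omega^{1/2}\|^2+O(R^2NP^{-1/2}\log N).
\end{align*}

To bound the main term, suppose that $\sum\omega_P(m)|a_m|^2=\sum\omega_P(n)|b_n|^2=1$. Writing $m=pm_1$ and $n=qn_1$, we get
\begin{multline*}
\Big|\sum_{m,n}\omega_P(m)\omega_P(n)a_mb_nv(mn)\Big|\\
\le\frac1{|\cP|^2}\sum_{m_1,n_1}\|M_{m_1n_1}(v)\|\Big(\sum_{p\in\cP}p^2|a_{pm_1}|^2\Big)^{1/2}\Big(\sum_{q\in\cP}q^2|b_{qn_1}|^2\Big)^{1/2}.
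\end{multline*}
We have $\sum_{m_1,p}p^2|a_{pm_1}|^2\le2P|\cP|$, and likewise for $b$. By Cauchy--Schwarz and the divisor bound, the right side is at most
\[
\frac{2P}{|\cP|}\Big(\sum_{m_1,n_1}\|M_{m_1n_1}(v)\|^2\Big)^{1/2}\le N^{1/2+o(1)}\|v\|_*.\qedhere
\]
\end{boldproof}

The next section is devoted to the following inverse theorem.

\begin{lemma}\label{inverse_lemma}
Let $w$ be $P^{100}$-linear on $(N,2N]$, and let $\delta=N^{-\eps}$ with $\eps>0$ small in terms of $\eta$. Then there is a $\delta^{-O_\eta(1)}$-major function $w^\sharp$ with $\|w-w^\sharp\|_*\ll\delta$.
\end{lemma}

\begin{boldproof}[Proof of Proposition \ref{structure_prop}]
Choose $\eta$ so small that Lemma \ref{short_lemma} applies to combinations of $u$ and the functions $e(ax/q)x^{it}$ with $|t|\le N^3$. Apply Lemma \ref{inverse_lemma} to each term in \ref{H3}, and bound the error term using \eqref{star_eq}. This gives a $Q$-major function $u^\sharp$, with $Q\le\delta^{-O_\eta(1)}$, such that $\|u-u^\sharp\|_*\le N^{o(1)}\delta$. For small $\eps$ we have $Q\le\min(N^\kappa,P^{1/100})$, and we conclude by Lemma \ref{short_lemma} with $R=1+Q^2$.
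\end{boldproof}


\section{Short bilinear sums: the proof of Lemma \ref{inverse_lemma}}\label{inverse_section}

In this section $\delta=N^{-\eps}$, where $\eps>0$ is fixed and small in terms of $\eta$. Exponents $O(1)$ depend only on $\eta$. Thus $\delta^{-O(1)}$ absorbs constants and logarithms, and is smaller than any of the powers of $P$ that appear. We write $\meas(E):=\int_Edx/x$.

Let $\theta$ be a step function from a set $S\subset\R_+$ to $\T$. We call it \textit{$(\delta,\epsilon)$-coherent} if
\[
\sum_{p,p'\in\cP}\meas\{x:\ px,p'x\in S,\ \|p\theta(px)-p'\theta(p'x)\|\le\epsilon\}\ge\delta P^2.
\]
An $H$-linear function has a \textit{frequency function} $\theta$, defined on the union $S$ of the pieces with $b\ne0$. We call the function coherent if $\theta$ is.

In the next two lemmas, $w$ is $H$-linear on $(Y,2Y]$, where
\[
N^{1/2}\le Y\le N,\qquad P^{99}\le H\le P^{100},\qquad P^{-90}\le\epsilon\le P^{-80}.
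\]
The conclusion of the first goes back to \cite{MRT}. The proof, which lifts the frequencies to larger and larger scales, follows Walsh \cite{Walsh1,Walsh2}; see also \cite{MRSTT}.

\begin{lemma}\label{coherent_lemma}
If $w$ is $(\delta,\epsilon)$-coherent, then there are a fraction $a/r$ with $r\le\delta^{-O(1)}$, a real number $|\tau|\le Y^2$, and a union of pieces in $S$ of total length at least $\delta^{O(1)}Y$, on which
\begin{equation}\label{log_eq}
\Big\|\theta(y)-\frac ar-\frac\tau y\Big\|\le\epsilon.
\end{equation}
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{coherent_lemma}]
Let $k$ be the least integer with $P^k\ge Y$. Put $\theta_0:=\theta$, $S_0:=S$, and $\epsilon_j:=(2/P)^j\epsilon$. For $1\le j\le k$ we construct a $(\delta^{O(1)},\epsilon_j)$-coherent step function $\theta_j$ on a set $S_j\subset[YP^j,2^{j+1}YP^j]$, such that each $z\in S_j$ has at least $\delta^{O(1)}P$ primes $p\in\cP$ with
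\begin{equation}\label{lift_eq}
z/p\in S_{j-1}\qquad\text{and}\qquad\|p\theta_j(z)-\theta_{j-1}(z/p)\|\le\epsilon_{j-1}/P.
\end{equation}

Suppose that $\theta_j$ is given. For $z>0$, join distinct primes $p,p'\in\cP$ if $z/p,z/p'\in S_j$ and
\[
\|p'\theta_j(z/p)-p\theta_j(z/p')\|\le\epsilon_j.
\]
Substituting $z=pp'x$ in the definition of coherence, we see that this graph has at least $\delta^{O(1)}P^2$ edges for all $z$ in a set $S_{j+1}$ of measure at least $\delta^{O(1)}$.

Fix $z\in S_{j+1}$ and an edge $(p,p')$. As $\gamma$ runs over the $p$ solutions of $p\gamma=\theta_j(z/p)$ in $\T$, the point $p'\gamma-\theta_j(z/p')$ runs over all solutions $\xi$ of $p\xi=p'\theta_j(z/p)-p\theta_j(z/p')$. So we can choose $\gamma_{p,p'}$ with
\[
p\gamma_{p,p'}=\theta_j(z/p),\qquad\|p'\gamma_{p,p'}-\theta_j(z/p')\|\le\epsilon_j/P.
\]
By Cauchy--Schwarz, some two vertices $p\ne\tilde p$ have at least $\delta^{O(1)}P$ common neighbors. For two such neighbors $p'$ and $p''$, write
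\[
\gamma_{p,p'}-\gamma_{p,p''}=(\gamma_{p,p'}-\gamma_{\tilde p,p'})+(\gamma_{\tilde p,p'}-\gamma_{\tilde p,p''})+(\gamma_{\tilde p,p''}-\gamma_{p,p''})
\]
and multiply by $\tilde pp'p''$. The right side becomes $O(P\epsilon_j)$, which is less than $1/p$. The left side is a multiple of $1/p$, and $p\nmid\tilde pp'p''$, so $\gamma_{p,p'}=\gamma_{p,p''}$. We let $\theta_{j+1}(z)$ be this common value, which gives \eqref{lift_eq}. All the data are step functions of $z$, so $\theta_{j+1}$ can be taken to be one too.

For $p\in\cP$, let $E_p$ be the set of $x$ such that $z=px$ lies in $S_{j+1}$ and satisfies \eqref{lift_eq}, at level $j+1$, with this prime. These sets lie in $S_j$, which has bounded measure, and their measures add up to at least $\delta^{O(1)}P$. By Cauchy--Schwarz, $\sum_{p,p'}\meas(E_p\cap E_{p'})\ge\delta^{O(1)}P^2$. So $\theta_{j+1}$ is $(\delta^{O(1)},\epsilon_{j+1})$-coherent, and the construction is complete.

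Now fix $z\in S_k$ and put $\gamma:=\theta_k(z)$. Applying \eqref{lift_eq} $k$ times gives at least $\delta^{O(1)}P^k$ integers $n=p_1\cdots p_k\asymp P^k$ such that
\begin{equation}\label{top_eq}
z/n\in S\qquad\text{and}\qquad\|n\gamma-\theta(z/n)\|\ll\epsilon/P.
\end{equation}
There are $O(Y/H)$ pieces, so one of them contains $z/n$ for at least $\delta^{O(1)}P^kH/Y$ of these $n$. Those $n$ lie in an interval of length $O(P^kH/Y)$, and $\theta$ is constant on the piece. By \ref{E4}, $\gamma=a'/r+\tau/z$ with
\[
r\le\delta^{-O(1)},\qquad|\tau|\le\delta^{-O(1)}\frac{\epsilon}{P}\cdot\frac{Y^2}{H}.
\]
Keep those $n$ in \eqref{top_eq} for which $na'\bmod r$ takes its most common value $a$. At the points $y=z/n$, the left side of \eqref{log_eq} is then $O(\epsilon/P)$. Since $\tau/y$ varies by at most $\delta^{-O(1)}\epsilon/P$ on a piece, \eqref{log_eq} holds throughout the pieces containing these points. A piece of length $\ell$ contains $O(1+\ell P^k/Y)$ points $z/n$, so these pieces have total length at least $\delta^{O(1)}Y$.
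\end{boldproof}

\begin{lemma}\label{split_lemma}
We can write $w=w_0+\sum_{1\le i\le\delta^{-O(1)}}w_i$, where each term is the restriction of $w$ to a union of pieces, and $w_0$ is not $(\delta,\epsilon)$-coherent. For $i\ge1$, the pieces of $w_i$ satisfy the conclusion of Lemma \ref{coherent_lemma} for some $a/r$ and $\tau$, and
\[
w_i(y)=e(ay/r+\tau\log y)\,v_i(y),
\]
where $|v_i|\le1$ and $\sum_y|v_i(y+1)-v_i(y)|\ll\epsilon Y$.
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{split_lemma}]
As long as the remaining function is coherent, remove the pieces provided by Lemma \ref{coherent_lemma}. This stops after $\delta^{-O(1)}$ steps. By \eqref{log_eq} and the mean value theorem, $v_i$ changes by $O(\epsilon)$ between consecutive integers in the same piece. The endpoints of the pieces contribute $O(Y/H)=O(\epsilon Y)$.
\end{boldproof}

\begin{lemma}\label{large_lemma}
Let $u$ be $P^{100}$-linear on $(N,2N]$. If $\|u\|_*\ge\delta$, then $u$ is $(\delta^{O(1)},P^{-80})$-coherent.
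\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{large_lemma}]
Let $\theta$ be the frequency function of $u$, defined on $S$. Put
\[
\mathcal E(w):=\frac1N\sum_x\Big|\sum_{p\in\cP}w(px)\Big|^2,
\]
which is the square of a seminorm. By \eqref{star_eq}, there are $\gg\delta^4P^2$ pairs $q,q'\in\cP$ for which $w(y):=u(qy)\overline{u(q'y)}$ has $\mathcal E(w)\gg\delta^4$. Fix such a pair. The function $w$ is $P^{99}$-linear on $(Y,2Y]$, where $Y=N/q$, and its frequency function is $\theta_w(y)=q\theta(qy)-q'\theta(q'y)$. Decompose it by Lemma \ref{split_lemma}, with parameters $\delta^5$ and $\epsilon=P^{-90}$.

For $p,p'\in\cP$, the sum $\sum_xw_0(px)\overline{w_0(p'x)}$ splits into $O(YP^{-99})$ geometric sums. Each is $O(1/\epsilon)$ unless $\|p\theta_w(px)-p'\theta_w(p'x)\|\le\epsilon$. As $w_0$ is not coherent, $\mathcal E(w_0)\ll P^{-8}+\delta^5$. Therefore $\mathcal E(w_i)\ge\delta^{O(1)}$ for some $i\ge1$.

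Write $w_i=e(ay/r+\tau\log y)v(y)$, and extend $v$ to a step function on $\R_+$, of total variation $O(V)$ with $V:=P^{-90}Y$. Split $\cP$ into residue classes modulo $r$, and replace the sum over $x$ by an integral, at a cost $O(P^2V/N)$ in $\mathcal E$. For some class $b$, we get
\[
\int_0^\infty\Big|\sum_{p\in\cP,\ p\equiv b\,(r)}p^{2\pi i\tau}v(px)\Big|^2\frac{dx}x\ge\delta^{O(1)}P^2.
\]
Let $\hat v(t):=\int v(y)y^{-it}dy/y$ and $\mathcal D(t):=\sum_{p\in\cP,\ p\equiv b\,(r)}p^{it}$. By Plancherel,
\[
\int_\R|\hat v(t)|^2|\mathcal D(2\pi\tau+t)|^2dt\ge\delta^{O(1)}P^2.
\]
We have $\int|\hat v|^2\ll1$. Also $\int|v(e^hy)-v(y)|^2dy/y\ll Vh$ for $h>0$, and averaging this over $h\le1/V'$ gives $\int_{|t|>V'}|\hat v|^2\ll V/V'$. Hence
\[
|\mathcal D(2\pi\tau+t)|\ge\delta^{O(1)}P\qquad\text{for some }|t|\le P^{-85}Y.
\]
Apply \ref{E3} to all the possible $b$ and $r$. It follows that $\tau$ lies within $O(P^{-85}Y)$ of one of $\delta^{-O(1)}$ numbers $\tau_0$, which do not depend on $q$ and $q'$. So, on a set of $y$ of measure at least $\delta^{O(1)}$, we have $qy,q'y\in S$ and
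\begin{equation}\label{pair_eq}
\Big\|q\theta(qy)-q'\theta(q'y)-\frac ar-\frac{\tau_0}y\Big\|\ll P^{-85}.
\end{equation}

By the pigeonhole principle, there are at least $\delta^{O(1)}P$ primes $q$ for which this holds with the same $q'$, $a/r$, and $\tau_0$. The corresponding sets $E_q$ lie in $(N/q',2N/q']$, so Cauchy--Schwarz gives $\sum_{q,q''}\meas(E_q\cap E_{q''})\ge\delta^{O(1)}P^2$. On $E_q\cap E_{q''}$, subtracting two instances of \eqref{pair_eq} gives $\|q\theta(qy)-q''\theta(q''y)\|\le P^{-80}$.
\end{boldproof}

It remains to treat slowly varying functions. As in \cite{MR}, the Mellin transform is enough for this.

\begin{lemma}\label{slow_lemma}
Let $v$ be a function on $(N,2N]$, with $|v|\le1$ and total variation $O(P^{-80}N)$. Then $\|v-v^\sharp\|_*\le\delta$ for a linear combination $v^\sharp$ of at most $\delta^{-O(1)}$ functions $x^{it}$, with $t\in\cT$, $|t|\le10N$, and coefficients of modulus at most $1$.
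\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{slow_lemma}]
Put $V:=P^{-80}N$. Extend $v$ to a step function on $\R_+$ that is invariant under $y\mapsto2y$, and let $g$ be its Fej\'er mean of order $N$, as a periodic function of $\log y$. Then $|g|\le1$, its variation over a period is $O(V)$, and $\sum_{y\sim N}|v(y)-g(y)|\ll V\log N$. By \eqref{star_eq}, we may replace $v$ by the restriction of $g$ to $(N,2N]$.

Let $v^\sharp$ consist of the terms of $g$ whose coefficients have modulus at least $\delta^3$. There are at most $\delta^{-6}$ of them. Write
\[
g'(y):=g(y)-v^\sharp(y)=\sum_{t\in\cT}a_ty^{it},\qquad|a_t|\le\delta^3,\qquad\sum|a_t|^2\le1.
\]
The coefficient of $y^{it}$ in $g$ is $O(V/|t|)$, so $g'$ has variation at most $\delta^{-O(1)}V$ over a period, and $|g'|\le\delta^{-O(1)}$.

By \ref{E2}, removing the restriction $pqx\sim N$ from the matrices $M_x$ costs a factor $O(\log N)$. We may also enlarge these matrices, so that $p$ and $q$ range over all integers in $(P,2P]$. Argue as in \eqref{star_eq}, and replace the sum over $x\asymp N/P^2$ by an integral. This gives $\|g'\|_*^4\ll(\log N)^4(\mathcal I+\delta^{-O(1)}P^{-78})$, where
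\[
\mathcal I:=\int_1^2\E_{q,q'\sim P}\Big|\E_{p\sim P}\,g'(pqx)\overline{g'(pq'x)}\Big|^2\frac{dx}x.
\]
Let $W(t):=\E_{p\sim P}\,p^{it}$. By \ref{E1} and partial summation, $|W(t)|^2\ll(1+|t|)^{-2}+N^{-c}$ for $|t|\le N^2$, with $c=c(\eta)>0$. By Parseval,
\[
\mathcal I\ll\sum_{\xi\in\cT}|W(\xi)|^2\,\E_{q,q'}|A_{q,q'}(\xi)|^2,\qquad A_{q,q'}(\xi):=\sum_ta_{t+\xi}\overline{a_t}\,(q/q')^{it}.
\]
Also by Parseval, $\sum_\xi|A_{q,q'}(\xi)|^2\le\sup|g'|^4$. For each $\xi$, putting $d_t:=a_{t+\xi}\overline{a_t}$, we have
\[
\E_{q,q'}|A_{q,q'}(\xi)|^2=\sum_{t,t'}d_t\overline{d_{t'}}|W(t-t')|^2\ll\sum_t|d_t|^2+N^{-c}\Big(\sum_t|d_t|\Big)^2\le\delta^6+N^{-c}.
\]
Hence $\mathcal I\ll\delta^6+\delta^{-O(1)}N^{-c}$, and the lemma follows.
\end{boldproof}

\begin{boldproof}[Proof of Lemma \ref{inverse_lemma}]
Apply Lemma \ref{split_lemma} with parameters $\delta^C$ and $\epsilon=P^{-80}$. If $C$ is large, then Lemma \ref{large_lemma} gives $\|w_0\|_*<\delta$. Each of the other terms has the form $e(ay/r)y^{it}v_i(y)$, with $|t|\ll N^2$. Changing $t$ by $O(1)$ and adjusting $v_i$, we may assume $t\in\cT$.

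Multiplication by $y^{it}$ preserves $\|\cdot\|_*$. Multiplication by $e(ay/r)$ increases it by a factor of at most $r$, as one sees by sorting the rows of $M_x$ according to $p\bmod r$. So we can apply Lemma \ref{slow_lemma} to each $v_i$, with a large enough power of $\delta$ in place of $\delta$, and add up the results.
\end{boldproof}


\section{Major arcs: the proof of Proposition \ref{criterion_prop}}\label{major_section}

We first show that \ref{H1} rules out correlation with large moduli. The argument is a quantitative form of the moment method that deduces Sarnak's conjecture from Chowla's \cite{Sarnak}.

\begin{lemma}\label{moment_lemma}
Suppose that $u$ satisfies \ref{H1}. There is $c=c(s)>0$ with the following property. Let $\chi$ be primitive modulo $q$, let $|t|\le N^3$ and $Z\geq 1$, and let $|\beta_l|\le1/\varphi(l)$ be supported on integers $l$ coprime to $q$ with $Z<ql\le N^c$. Then
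\[
\Big\langle\chi(x)x^{it}\sum_l\beta_lc_l(x),\,u\Big\rangle\ll Z^{-c}.
\]
The same holds with an extra factor $\log x/\log2N$.
\end{lemma}

\begin{boldproof}[Proof of Lemma \ref{moment_lemma}]
On blocks of length $J\le N^{1/2}$, the function $t\log x$ is a polynomial of degree $8$ up to $O(1/N)$. So $u'(x):=\overline{u(x)}x^{it}N/x$ satisfies \ref{H1} with an exponent $s'=s+O(1)$, with or without the extra factor.

Restrict $l$ to a dyadic range $Y/2<l\le Y$. Put $R:=qY$, $g:=\sum_l\beta_lc_l$, and $G:=\chi g$. It suffices to prove that $\E_{x\sim N}G(x)u'(x)\ll R^{-c}$. For any $\eps>0$ we can write
\begin{equation}\label{divisor_eq}
g(x)=\sum_{d\le Y,\ (d,q)=1}\lambda_d1_{d\mid x}\qquad\text{with}\qquad\lambda_d\ll Y^\eps.
\end{equation}

Fix an integer $k\ge2s'$. For $j_1,\dots,j_{2k}\in[1,J]$, consider the average of $\prod_iG(x+j_i)$ over $x\sim N$, where any of the factors may be conjugated. By \eqref{divisor_eq}, it equals the mean over a full period up to $O(R^{O(k)}/N)$, and that mean is $O(Y^\eps)$.

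Suppose that $j_1$ differs from the other $j_i$. The mean is the product of the corresponding means for $\chi$ and for $g$, and Lemma \ref{character_lemma} bounds the first. In the second, expand $g(x+j_i)$ by \eqref{divisor_eq} for $i\ge2$. The conditions $d_i\mid x+j_i$, if compatible, put $x$ in one class $x_0$ modulo $L:=[d_2,\dots,d_{2k}]$. The mean of $c_l(x+j_1)$ over this class vanishes unless $l\mid L$. In that case its modulus is at most
\[
(l,x_0+j_1)\le\prod_{i\ge2}(d_i,j_1-j_i)\le J^{2k}.
\]
The sum of $1/L$ over the $d_i$ with $l\mid L$ is $O(Y^\eps/l)$. So the mean for $g$ is $O(J^{2k}Y^{\eps-1})$, and the mean for $G$ is $O(J^{4k}R^{-1/7k})$.

Take $J:=\lceil2R^{1/100k^2}\rceil$. Only $O(J^k)$ tuples have no isolated entry. So, if $c$ is small, then for any bounded vector $w$,
\[
\E_{x\sim N}\Big|\sum_{j\le J}w_jG(x+j)\Big|^{2k}\ll J^kR^\eps+J^{6k}R^{-1/7k}\ll J^kR^\eps.
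\]
Now average over shifts by $j\le J$, approximate each block of $u'$ using \ref{H1}, and apply H\"older's inequality. This gives
\[
\E_{x\sim N}G(x)u'(x)\ll\frac{R^\eps}J+\frac1J\big(J^{s'}J^kR^\eps\big)^{1/2k}\ll J^{-1/4}R^\eps,
\]
which suffices for small $\eps$.
\end{boldproof}

For a primitive character $\chi$ of conductor $q_\chi$, define
\[
\Lambda_{\chi,Z}:=\frac{q_\chi}{\varphi(q_\chi)}\,\chi\sum_{\substack{l\le Z/q_\chi\\(l,q_\chi)=1}}\frac{\mu(l)}{\varphi(l)}c_l,
\]
so that $\Lambda_{1,Z}=\Lambda_Z$. Similar approximants appear in \cite{Green}. The Fourier series of $\chi c_l$ involves only fractions with exact denominator $q_\chi l$. If $q_\chi\mid q$ and $q\le Z$, then the terms with $q_\chi l\mid q$ add up to $\frac q{\varphi(q)}\chi(x)1_{(x,q)=1}$. Therefore, for $q\le Z$,
\begin{equation}\label{projection_eq}
\E_x\,\Lambda_{\chi,Z}(x)e(-ax/q)=\frac{1_{q_\chi\mid q}}{\varphi(q)}\sum_{\substack{b\bmod q\\(b,q)=1}}\chi(b)e(-ab/q).
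\end{equation}

\begin{boldproof}[Proof of Proposition \ref{criterion_prop}]
Choose $\upsilon$ small in terms of $s$, and then $\kappa$ small in terms of $\upsilon$. Put $U=N^\upsilon$ and $Q=N^\kappa$. Proposition \ref{structure_prop} gives $u=u^\sharp+u^\flat$, where $u^\sharp$ is $Q$-major and $\|u^\flat\|_{\II}\ll N^{-c}$. Let $\cT_0\subset\cT$ consist of $0$ and the values of $t$ that occur in $u^\sharp$. Below, $\chi$ ranges over the primitive characters of conductor at most $Q$, and $t$ ranges over $\cT_0$.

We call a quantity \textit{negligible} if it is bounded by a negative power of $N$. At scale $N$, the exponent in \ref{E1} is absolute. So its errors remain negligible after multiplication by $U^{O(1)}$, and partial summation allows a factor $\log x$.

\smallskip
\noindent\textbf{\textit{Step 1: Vaughan's identity.}} On $(N,2N]$ we have $\Lambda=\Lambda_\I+\Lambda_{\II}$, where $\Lambda_{\II}:=\mu_{>U}*(\Lambda_{>U}*1)$ and
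\[
\Lambda_\I(x)=\sum_{d\le U^2}(\lambda_d\log x+\lambda_d')1_{d\mid x}=\sum_{l\le U^2}(\beta_l\log x+\beta_l')c_l(x).
\]
Here $\lambda_d,\lambda_d'\ll\log N$. Since $1_{d\mid x}=\frac1d\sum_{l\mid d}c_l(x)$, we get $\beta_l,\beta_l'\ll(\log N)^2/l$. A dyadic decomposition shows that $\langle\Lambda_{\II},u^\flat\rangle$ is negligible.

\smallskip
\noindent\textbf{\textit{Step 2: The coefficients.}} Put $\psi(\chi,t):=\langle\Lambda,\chi x^{it}\rangle/\log2$. We claim that
\begin{equation}\label{l1_eq}
\sum_{\chi,t}|\psi(\chi,t)|\ll(\log N)^{O(1)},
\end{equation}
with an absolute exponent. By \ref{E1}, up to negligible errors $\Lambda_\I$ contributes only when $\chi=1$, and then it contributes $O((\log N)^3/(1+|t|))$. This is acceptable.

For $M\ge U$, consider the $O(Q^3)$ functions $\chi(m)m^{it}$ on $m\sim M$, with the weight $1/m$. By \ref{E1} and the choice of $\kappa$, distinct ones have inner product $O(Q^{-3})$. So their Gram matrix has bounded norm, and
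\begin{equation}\label{bessel_eq}
\sum_{\chi,t}\Big|\sum_{m\sim M}\frac{a_m\bar\chi(m)m^{-it}}m\Big|^2\ll\sum_{m\sim M}\frac{|a_m|^2}m.
\end{equation}
Now split $\Lambda_{\II}$ dyadically, separate its two variables by \ref{E2}, and apply Cauchy--Schwarz and \eqref{bessel_eq}. This proves \eqref{l1_eq}.

\smallskip
\noindent\textbf{\textit{Step 3: A model for $\Lambda_{\II}$.}} Define
\[
g(x):=\sum_{\chi,t}\psi(\chi,t)\Lambda_{\chi,Q}(x)x^{it}-\sum_{l\le Q}(\beta_l\log x+\beta_l')c_l(x).
\]
We claim that $\langle\Lambda_{\II}-g\omega_U,u^\sharp\rangle$ is negligible. Let $\xi(x)=e(ax/q)x^{it_0}$ be one of the functions in $u^\sharp$. By \ref{E1} and \eqref{projection_eq}, the inner product of the first sum in $g$ with $\xi$ is
\[
\sum_{q_\chi\mid q}\langle\Lambda,\chi x^{it_0}\rangle\,\frac1{\varphi(q)}\sum_{(b,q)=1}\chi(b)e(-ab/q),
\]
up to a negligible error. This is the expansion of $\langle\Lambda,\xi\rangle$ in characters, apart from the powers of primes dividing $q$. The second sum in $g$ differs from $\Lambda_\I$ by terms with $l>Q$, for which $c_l(x)e(-ax/q)$ has mean zero. Finally, $\omega_U-1$ is an average of functions $c_p$ with $p>Q$, so all the periodic functions occurring in $g(\omega_U-1)\bar\xi$ have mean zero. The claim follows from \ref{E1}.

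Next, $\langle g\omega_U,u^\flat\rangle$ is negligible as well. Indeed, it equals
\[
\frac1{|\cP_U|}\sum_{p\in\cP_U}\sum_n\frac{g(pn)\overline{u^\flat(pn)}}n.
\]
For $p\in\cP_U$ we have $\Lambda_{\chi,Q}(pn)=\chi(p)\Lambda_{\chi,Q}(n)$, and $c_l(pn)=c_l(n)$ for $l\le Q$. Moreover $|c_l(n)|\le(l,n)$, so $\Lambda_{\chi,Q}(n)$ and $\sum_{l}(|\beta_l|+|\beta_l'|)|c_l(n)|$ are bounded by $N^{o(1)}$. By \eqref{l1_eq}, the expression above is therefore at most $N^{o(1)}\|u^\flat\|_{\II}$.

\smallskip
\noindent\textbf{\textit{Step 4: Removing the large moduli.}} Steps 1 and 3 show that, up to a negligible error,
\[
\langle\Lambda,u\rangle=\langle\Lambda_\I+g+g(\omega_U-1),u\rangle.
\]
The function on the right is a combination of terms $\chi(x)x^{it}c_l(x)$, some with a factor $\log x$, and $q_\chi l\le U^2$ in all of them. For the last summand we use $c_lc_p=c_{lp}$ and $1/|\cP_U|\ll\log N/\varphi(p)$.

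Let $Z_0:=(\log N)^{B_0}$, where $B_0\ge B$ is large. By Lemma \ref{moment_lemma} and \eqref{l1_eq}, the terms with $q_\chi l>Z_0$ contribute $O(Z_0^{-c}(\log N)^{O(1)})$, where now $c=c(s)$. They include all of $g(\omega_U-1)$. The remaining terms of $\Lambda_\I$ cancel against those in $g$. Hence, for $B_0$ large enough,
\[
\langle\Lambda,u\rangle=\sum_{q_\chi\le Z_0}\Big\langle\Lambda_{\chi,Z_0}\sum_t\psi(\chi,t)x^{it},\,u\Big\rangle+O\big((\log N)^{-cB}\big).
\]

Put $\psi'(\chi,t):=\psi(\chi,t)-1_{\chi=1,\,t=0}$. For $q_\chi\le Z_0$ and any fixed $A$, \ref{E5} and \eqref{l1_eq} give $\sum_t|\psi'(\chi,t)|^2\ll(\log N)^{-A}$. By Cauchy--Schwarz and the dual form of \eqref{bessel_eq}, the $\psi'$ contribute $O(Z_0^{O(1)}(\log N)^{-A/2})$ in total. Taking $A$ large, we obtain
\[
\langle\Lambda-\Lambda_{Z_0},u\rangle\ll(\log N)^{-cB}\le Z^{-c}.
\]
Finally, Lemma \ref{moment_lemma} with $q=1$ gives $\langle\Lambda_{Z_0}-\Lambda_Z,u\rangle\ll Z^{-c}$.
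\end{boldproof}


\section{Mixing examples, special flows, and products}\label{applications_section}

\subsection{Mixing examples}
Fayad \cite{Fayad} constructed a minimal linear flow on $\T^3$ and a positive analytic $\rho$ for which the time change is mixing. All non-zero times of such a flow are totally ergodic, so Theorem \ref{main_thm} answers the question from \cite{Kanigowski}:

\begin{corollary}
There is a real analytic diffeomorphism of $\T^3$ that is mixing for an analytic invariant measure, and all of whose orbits are equidistributed at prime times.
\end{corollary}

\subsection{Special flows}
The next statement is the analogue for primes of \cite[Corollary 1]{deFaveri}, for smooth roofs and in any dimension.

\begin{corollary}\label{special_cor}
Consider the special flow over a minimal translation of $\T^d$ under a positive roof $F\in C^\infty(\T^d)$. Each totally ergodic map of this flow satisfies a prime number theorem, with all orbits equidistributed at prime times.
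\end{corollary}

\begin{boldproof}[Proof of Corollary \ref{special_cor}]
Let $\beta$ be the translation vector. Choose $0<m<\min F$ and a smooth function $b\ge0$ of integral $1$, compactly supported in $(0,1)$. For $0\le r<1$, set
\[
\rho(x+r\beta,r):=m+(F(x)-m)b(r).
\]
This is a smooth positive function on $\T^{d+1}$. The flow of $(\beta,1)/\rho$ returns to $\T^d\times\{0\}$ by the translation, after time $F$. So it is topologically conjugate to the special flow, and Theorem \ref{main_thm} applies.
\end{boldproof}

\subsection{Products}
Conditions \ref{H1}--\ref{H3} are preserved under finite products, with the exponents $s$ adding up. So the proofs of Theorems \ref{main_thm} and \ref{quant_thm} also give the following.

\begin{corollary}
Let $T^{(1)},\dots,T^{(k)}$ be time-one maps of smooth time changes of linear flows on tori. Then Theorem \ref{quant_thm} holds with $f(T_ny)$ replaced by $\prod_if_i((T^{(i)})^ny_i)$, for smooth $f_i$, with $c$ depending only on the dimensions. If all powers of $T^{(1)}\times\dots\times T^{(k)}$ are uniquely ergodic, then this product satisfies a prime number theorem.
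\end{corollary}


\end{document}
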